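# Smooth projective schemes of general type over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $M_{1,n}$ for $n\ge5$ and $M_{2,n}$ for $n\ge7$ have compactifications that are smooth projective *schemes* over $\mathbb Z$. Hence, in every dimension $\ge18$, there are projective varieties of general type over $\mathbb Q$ with good reduction at every prime. This settles the question whether a smooth projective scheme over $\mathbb Z$ can have non-negative Kodaira dimension.

## 1. Introduction

Shafarevich's problem on curves with everywhere good reduction leads to a question discussed by Grothendieck and Mazur [Ma, pp. 242–243]: which schemes are smooth and projective over $\mathbb Z$?

**Previous results.** Most known results are restrictions.

- Abrashkin [Ab] and Fontaine [Fo] proved that the generic fibre has $h^{i,j}=0$ for $i\ne j$ and $i+j\le3$.
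- Schröer [Sch] excluded Enriques surfaces.
- Assuming the Hasse–Weil conjecture, Chenevier [Ch] excluded hypersurfaces of degree $\ge3$ in $\mathbb P^{n-1}$ for $3\le n\le555$.

The known examples of positive dimension have Kodaira dimension $-\infty$. The most recent include the Fano threefolds of Ito, Kanemitsu, Takamatsu and Tanaka [IKTT]. The 2026 survey of Bernasconi, Martin and Patakfalvi [BMP, §1] states as open "whether there exist smooth projective schemes over $\mathbb Z$ with non-negative Kodaira dimension".

The stacks $\overline{\mathcal M}_{g,n}$ are smooth and proper over $\mathbb Z$, but they do not answer this question. Their coarse spaces have wild quotient singularities, and no general method resolves these to something smooth over $\mathbb Z$.

**New results.**

**Theorem A.** *Let $g\in\{1,2\}$ and $n\ge2g+3$. There is a smooth projective $\mathbb Z$-scheme $X_{g,n}$, with geometrically connected fibres, containing $M_{g,n}$ as a fibrewise dense open subscheme.*

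The bound on $n$ is sharp, since for $n\le2g+2$ some smooth pointed curves have automorphisms.

**Corollary B.** *For every $d\ge18$ there is a smooth projective $\mathbb Z$-scheme of relative dimension $d$ whose fibres are all geometrically connected and of general type. The generic fibre of $X_{1,11}$ has Kodaira dimension $0$. Every positive integer is also the Kodaira dimension of the generic fibre of a smooth projective $\mathbb Z$-scheme.*

**Corollary C.** *For even $k\ge12$, the $\ell$-adic Galois representation attached to the cusp forms of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$ is a subquotient of $H^{k-1}(X_{1,k-1,\overline{\mathbb Q}},\mathbb Q_\ell)$. In particular, the cohomology of $X_{1,11}$ is not of Tate type, and for no prime $p$ is $\#X_{1,11}(\mathbb F_{p^r})$ a polynomial in $p^r$.*

"General type" means that the canonical bundle is big. We do not claim that it is ample.

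**Method.** Bartling and Ito [BI] compute Brauer groups of $\overline{\mathcal M}_{1,n}$ by trading stable curves for the Gorenstein curves of Smyth [Sm] and Lekili–Polishchuk [LP]. They then carry a birational invariant along the blow-ups of [BD] that join the models. We make the same trade over $\mathbb Z$ in order to remove wild automorphisms. The invariants we carry are the Kodaira dimension and the holomorphic forms.

The Gorenstein models are singular, but their singularities are cones that can be resolved over $\mathbb Z$ (§3). In genus one, [LP] supplies a suitable model. In genus two we construct one by invariant theory (§§4–7). The construction extends Knudsen's stabilization [Kn] to Gorenstein curves. The curves that occur are akin to those in [Ba], and include tailed ribbons in the sense of [BC].

## 2. Results used

Points are geometric points, with values in an algebraically closed field $k$. In deformation arguments $k=\overline{\mathbb F}_p$, and deformations are over Artin local $W(k)$-algebras.

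Two pointed schemes of finite type over $\mathbb Z$ are *equivalent* if some pointed scheme maps smoothly to both. A family of curves is *versal* at a point if the completion of the base there is formally smooth over the deformation functor of the fibre.

**(R1) Deformations** ([St, "Deformation Problems"], [Ar, Cor. 2.6]). The deformation functor of a reduced proper curve is formally smooth over the product of the deformation functors of its singularities. These have hulls, and complete intersection singularities are unobstructed. Two pointed schemes are equivalent if their completed strict local rings become $W(k)$-isomorphic after adjoining variables.

**(R2) The cones $U_m$** ([LP, Prop. 1.1.5, Cors. 1.1.6–1.1.7, Thm. 1.4.2]). Let $m\ge5$. Consider tuples $(C,p_1,\dots,p_m,\eta)$ where:

- $C$ is a reduced connected projective curve of arithmetic genus one;
- the $p_i$ are distinct smooth points, with $h^0(\mathcal O(p_i))=1$ and $\mathcal O(\sum p_i)$ ample;
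- $\eta$ is a basis of $H^0(\omega_C)$.

These are represented by a flat affine $\mathbb Z$-scheme $U_m$. Rescaling $\eta$ grades its ring. The ring is generated over $\mathbb Z$ by its degree one part, which is free of rank $(m-1)(m-2)/2$. Moreover $U_5=\mathbb A^6$, and $U_{m+1}$ is the complement of the marked points in the universal curve over $U_m$.

By induction, the fibres of $U_m$ over $\mathbb Z$ are geometrically irreducible of dimension $m+1$. The conditions above are open, so the universal curve is versal everywhere.

**(R3) Invariant theory** ([Se], [Al, §§8.3, 9]). Let $W$ be projective over an affine scheme of finite type over $\mathbb Z$. Let $\mathrm{GL}_2$ act on $W$ with an ample linearized line bundle, and suppose $H^0(W,\mathcal O)^{\mathrm{GL}_2}=\mathbb Z$. Let $W^{ss}$ be the locus where some invariant section of a positive power is nonzero. If all stabilizers on $W^{ss}$ are finite, then $[W^{ss}/\mathrm{GL}_2]$ has finite inertia and its coarse space is projective over $\mathbb Z$.

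**(R4) Destackification** ([Be, Thm. 1.2]). Let $\mathcal X$ be a smooth algebraic stack of finite presentation over $\mathbb Z$, with finite inertia and diagonalizable stabilizers. There is a sequence of blow-ups and root constructions, with $\mathbb Z$-smooth centres of positive codimension, after which the coarse space is smooth over $\mathbb Z$. The sequence is functorial for smooth stabilizer-preserving morphisms.

## 3. Elliptic cones and genus one

Let $\mathcal O$ be a complete reduced curve singularity with $m$ branches. Its seminormalization is $\mathcal O^{sn}=k\oplus\mathfrak n$, where $\mathfrak n=\bigoplus t_ik[[t_i]]$. Its *genus* is the length of $\mathcal O^{sn}/\mathcal O$. We recall Smyth's classification [Sm], with a proof valid in all characteristics.

**Lemma 3.1.** *A Gorenstein singularity of genus $0$ is a node. One of genus $1$ is the elliptic $m$-fold point*
$$\{(f_i)\in\mathcal O^{sn}:\textstyle\sum f_i'(0)=0\}.$$

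*Proof.* Write the conductor as $\bigoplus t_i^{a_i}k[[t_i]]$. The Gorenstein condition says $\sum a_i=2(m-1+\text{genus})$. In genus $0$ all $a_i=1$, so $m=2$.

In genus $1$, the maximal ideal $\mathfrak m$ kills $\mathcal O^{sn}/\mathcal O$. It is therefore an ideal of colength two in $\mathcal O^{sn}$, and contains $\mathfrak n^2$. Thus all $a_i\le2$, and so all $a_i=2$. The hyperplane $\mathfrak m/\mathfrak n^2\subset\mathfrak n/\mathfrak n^2$ then contains no $t_i$. Rescale the $t_i$. ∎

For $m\le4$ the elliptic $m$-fold point has embedding dimension $\le3$. Being Gorenstein, it is then a complete intersection.

An *elliptic cone* is a finite, possibly empty, product of schemes $U_m$ with $m\ge6$. A scheme of finite type over $\mathbb Z$ has *elliptic cone singularities* if, for all $p$, each $\overline{\mathbb F}_p$-point is equivalent to the vertex of an elliptic cone. For a stack we impose this on a smooth atlas.

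**Lemma 3.2.**

1. *Suppose a family is versal at $b$, and the fibre is reduced with only complete intersection singularities and elliptic points. Then $b$ is equivalent to the vertex of $\prod U_m$, with one factor for each elliptic $m$-fold point with $m\ge6$.*
2. *A point of $U_m$ outside the vertex is either smooth over $\mathbb Z$ or equivalent to the vertex of $U_l$ for some $6\le l<m$.*

*Proof.* Let $(C,p_i,\eta)\in U_m(k)$. By Serre duality $\eta(p_i)\ne0$ for all $i$. Every component contains some $p_i$, so $\eta:\mathcal O_C\to\omega_C$ is injective. Both sheaves have Euler characteristic zero, so this map is an isomorphism and $C$ is Gorenstein.

The arithmetic genus is the sum of three terms: the genera of the normalized components, the genera of the singularities, and the first Betti number of the graph whose edges are the branches joining singular points to components. So either $C$ is nodal, or it has exactly one elliptic $l$-fold point and is otherwise nodal. In the second case all components are rational and the graph is a tree. The $l$ branches then lie on distinct components, so $l\le m$.

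If $l=m$, then $C$ consists of $m$ lines through the singular point, each with one marked point. Put the singular point at $t_i=0$ and $p_i$ at $t_i=\infty$. Scaling all $t_i$ simultaneously preserves the pointed curve and rescales $\eta$. So this point of $U_m$ is $\mathbb G_m$-fixed and is the vertex. Conversely, this curve satisfies the conditions in (R2).

Thus the vertex of $U_m$ is versal for the elliptic $m$-fold point. Now (1) follows from (R1) and the smoothness of $U_5$, and (2) follows from (1). ∎

**Proposition 3.3.** *A stack $\mathcal X$ with elliptic cone singularities becomes smooth over $\mathbb Z$ after finitely many blow-ups, which do not change its smooth locus.*

*Proof.* The stack is flat over $\mathbb Z$ with locally constant fibre dimension. On an atlas $X$ put
$$e(x)=\dim T_x(X_k)-\dim_xX_k.$$
This function is upper semicontinuous, invariant under equivalence and additive on products. It vanishes exactly on the smooth locus. At the vertex of $U_m$ it equals $m(m-5)/2$, in every characteristic. By Lemma 3.2(2), an elliptic cone has elliptic cone singularities, and $e$ is strictly smaller off its vertex section than on it.

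Suppose the maximum $e_0$ of $e$ is positive. Let $\mathcal Z\subset\mathcal X$ be the reduced closed substack where $e=e_0$. Near a closed point of $\mathcal Z$ choose smooth maps $\mathcal X\leftarrow V\to K$ as in the definition. The preimages in $V$ of $\mathcal Z$ and of the vertex section of $K$ are reduced and have the same support, so they are equal.

Hence $\mathrm{Bl}_{\mathcal Z}\mathcal X$ and $\mathrm{Bl}_0K$ have the same pullback to $V$. Since $\mathcal O(K)$ is generated in degree one, $\mathrm{Bl}_0K$ is a line bundle over $\operatorname{Proj}\mathcal O(K)$, and $K\setminus0$ is a $\mathbb G_m$-torsor over the same scheme. Each point of $\mathrm{Bl}_0K$ is therefore equivalent to a point of $K\setminus0$.

So $\mathrm{Bl}_{\mathcal Z}\mathcal X$ has elliptic cone singularities and satisfies $e<e_0$. Conclude by induction on $e_0$. ∎

**Proof of Theorem A for $g=1$.** The projective scheme $\operatorname{Proj}\mathcal O(U_n)=[(U_n\setminus0)/\mathbb G_m]$ has elliptic cone singularities, and its smooth locus contains $M_{1,n}$ as an open subscheme. Let $X_{1,n}$ be its resolution from Proposition 3.3. It is smooth and projective over $\mathbb Z$ with geometrically irreducible generic fibre. So all its fibres are geometrically irreducible, and $M_{1,n}$ is dense in each. ∎

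## 4. Stabilization of Gorenstein curves

Let $C\to S$ be flat and projective, with Gorenstein fibres of pure dimension one, possibly non-reduced. Let $D$ be a sum of disjoint sections in the smooth locus. Let $q$ be any section, with ideal $I$. Following Knudsen [Kn], put
$$\mathcal K=(I^\vee\oplus\mathcal O(D))/\mathcal O,\qquad c:C'=\operatorname{Proj}\operatorname{Sym}\mathcal K\to C.$$
The quotient $I^\vee/\mathcal O$ of $\mathcal K$ defines a lift $p$ of $q$. The quotient $\mathcal O(D)/\mathcal O$ defines a lift $D'$ of $D$.

**Lemma 4.1.**

1. *The family $C'\to S$ is flat with Gorenstein fibres of pure dimension one, and its formation commutes with base change. The sections $D'$ and $p$ are disjoint and lie in the smooth locus. Also $Rc_*\mathcal O=\mathcal O$.*
2. *Over $k$, the map $c$ is an isomorphism if $q$ is a smooth point outside $D$. Otherwise it contracts one projective line, containing $p$, to $q$, and is an isomorphism elsewhere.*
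3. *The construction identifies deformations of $(C,D,q)$ with deformations of $(C',D',p)$.*

*Proof.* Away from $q$ nothing changes. Near a point of $q\cap D$, choose an étale coordinate $x$ with $D=\{x=0\}$ and $q=\{x=a\}$. Then
$$C'=\{(x-a)Z=xU\}\subset C\times\mathbb P^1,\qquad p=\{U=0\},\qquad D'=\{Z=0\},\tag{4.1}$$
and (1) and (2) are clear there.

Elsewhere we may take $D=\emptyset$ and work on affine charts $\operatorname{Spec}A\to\operatorname{Spec}R$. By duality, $\operatorname{Ext}^i_A(A/I,A)$ vanishes for $i\neq1$ and is an invertible $R$-module for $i=1$, compatibly with base change. So locally $J:=I^\vee=A\oplus Rz$, also compatibly with base change. Write $\varphi:I\to A$ for multiplication by $z$. Then
$$\operatorname{Sym}J=A[U,Z]/(aZ-\varphi(a)U:a\in I).$$
Using $A=R\oplus I$ and comparing highest powers of $Z$ gives
$$\operatorname{Sym}^dJ=AU^d\oplus RU^{d-1}Z\oplus\dots\oplus RZ^d.$$
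So $C'$ is flat. Also $p=\{U=0\}$ is both a section and a relative Cartier divisor, so $C'$ is smooth along it.

For large $d$ we have $Rc_*\mathcal O(dp)=\operatorname{Sym}^dJ$. The sequences $0\to\mathcal O((d-1)p)\to\mathcal O(dp)\to\mathcal O_p\to0$ give the same for all $d\ge0$, by descending induction.

Now let $R=k$. If $q$ is smooth, then $J$ is invertible and $c$ is an isomorphism. If $q$ is singular, then $I$ is not invertible, so $\varphi(I)\subset I$ and $c^{-1}(q)=\mathbb P^1$. This proves (2).

It remains to check the Gorenstein property at the point $Z=\alpha U$ of this line. Choose a nonzerodivisor $t\in I$, and replace $z$ by $z-\alpha+\beta t$ for general $\beta\in k$. The point becomes $Z=0$, and $z$ becomes a unit in the total ring of fractions of $A$. Then $\varphi$ is injective. Looking at constant terms in $Z$ shows that $Z$ is a nonzerodivisor on the chart $U=1$.

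The quotient by $Z$ is the Artin ring $A/zI$. Its dualizing module is
$$\operatorname{Ext}^1_A(A/zI,A)=z^{-1}J/A=(Az^{-1}+A)/A,$$
which is cyclic. So $C'$ is Gorenstein of dimension one at this point. This proves (1).

For (3), take a deformation of $(C',D',p)$ over an Artin ring $R$. Since $R^1c_*\mathcal O=0$, induction on the length of $R$ shows that $c_*\mathcal O_{C'_R}$ defines a flat deformation $C_R$ of $C$. Let $q_R$ and $D_R$ be the images of the sections. In the same way, $c_*\mathcal O(p_R)$ is flat and lifts $c_*\mathcal O(p)$.

If $q\notin D$, multiplication gives a map $c_*\mathcal O(p_R)\to I_R^\vee$. It is an isomorphism on the closed fibre, hence an isomorphism. The resulting map $C'_R\to\operatorname{Proj}\operatorname{Sym}I_R^\vee$ is an isomorphism for the same reason.

If $q\in D$, choose $x$ and $a$ on $C_R$ as above. Lift $Z/U$ to a section $z$ of $c_*\mathcal O(p_R)$, and subtract a constant so that $z$ vanishes on $D'_R$. The function $(x-a)z$ on $C_R$ vanishes on $D_R$ and lifts $x$, so it is a unit times $x$. After rescaling $z$, the pair $(1,z)$ identifies $C'_R$ with (4.1).

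Together with $c_*\mathcal O=\mathcal O$, this shows that the two constructions are mutually inverse. ∎

When $q$ is a node or a marked point, this is the usual insertion of a line with three special points.

## 5. A tower of pointed curves of genus two

### 5.1. Construction

Let $\Sigma$ be the total space of $\mathcal O_{\mathbb P^1}(3)$ over $\mathbb Z$, with coordinates $(x,y)$. Let $B_0=\mathbb A^{11}$ parametrize pairs $h=\sum_{i\le3}h_ix^i$ and $f=\sum_{i\le6}f_ix^i$. Let $\mathcal C_0\subset\Sigma\times B_0$ be the family
$$y^2+hy=f.$$
A non-reduced fibre has equation $(y-g)^2=0$. We call it a *ribbon*.

The vector group $N$ of binary cubics acts by $y\mapsto y+g(x)$, and so by
$$(h,f)\mapsto(h-2g,\ f+hg-g^2).$$
A matrix in $\mathrm{GL}_2$ acts on $\Sigma\subset\mathbb P(1,1,3)$ linearly on the first two coordinates and by its determinant on the third. Put $G=N\rtimes\mathrm{GL}_2$.

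The relative dualizing sheaf of $\mathcal C_0$ is generated by the residue forms $\eta=dx/(2y+h)$ and $x\eta$. Let $\lambda$ be the determinant of their span. It is a trivial line bundle with a nontrivial $G$-linearization. Classically (see [Li]), the discriminant is an invariant section of $\lambda^{10}$ over $\mathbb Z$ that is nonzero exactly at the smooth curves. The quotient stack of this open set by $G$ is $\mathcal M_2$.

Put $D_0=\emptyset$. For $j\geq1$ put $B_j=\mathcal C_{j-1}$. Pull $(\mathcal C_{j-1},D_{j-1})$ back to $B_j$ and apply §4 to the diagonal section $q_j$. This gives a family $\mathcal C_j\to B_j$ with marked divisor $D_j=D_{j-1}'+p_j$. Write $c:\mathcal C_j\to\mathcal C_{j-1}$ for the map that is the contraction on each fibre. Everything is $G$-equivariant.

A point $b\in B_n(k)$ is thus a curve $C_0$ together with successive points $q_j\in C_{j-1}$ for $1\le j\le n$. Let $x_j\in\mathbb P^1$ be the image of $q_j$. We say that the index $j$ *lies over* $x_j$.

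The maps $B_n\to B_0$ are flat and projective, and $B_n$ is Gorenstein. If $C_0$ is reduced, then so is $C_n$, being Cohen–Macaulay and generically reduced.

Let $B_n^\circ$ be the open set where $C_n$ is smooth. Then $[B_n^\circ/G]=\mathcal M_{2,n}$. By flatness and induction, $B_n^\circ$ is dense and $B_{n,\overline{\mathbb Q}}$ is irreducible.

**Lemma 5.1.** *The family $(\mathcal C_n,D_n)\to B_n$ is versal everywhere. Hence so is the unpointed family.*

*Proof.* Let $n=0$. We have $H^0(C_0,\mathcal O)=k$ and $H^1(\omega^3)=H^1(\omega^6)=0$. So on any deformation of $C_0$, the modules $H^0(\omega^d)$ for $d=1,3,6$ are free and commute with base change.

Given an equation over a quotient of the base ring, lift $\eta$, $x\eta$ and $y\eta^3$. Express $(y\eta^3)^2$ in the basis $x^i\eta^6$ ($i\le6$), $x^iy\eta^6$ ($i\le3$) of $H^0(\omega^6)$. This lifts the equation. The deformation maps to the curve with the lifted equation, isomorphically on the closed fibre and hence isomorphically.

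Inductively, $B_j$ is formally smooth over the deformations of $(C_{j-1},D_{j-1},q_j)$, by base change. Apply Lemma 4.1(3). ∎

### 5.2. Old, new and singular indices

Define closed subsets $Z_j\subset\mathcal C_j$ by $Z_0=\emptyset$ and $Z_j=c^{-1}(Z_{j-1})\cup p_j$. By induction, in a fibre each connected component of $Z_j$ is one of the following:

- a marked point;
- a nodal tree of lines containing marked points, attached to the rest of the curve at one node, with at least three special points on each line.

Let $Y_j$ be the set of singular points of fibres that lie outside $Z_j$. Lemma 4.1 gives
$$Y_j=\operatorname{Sing}(\mathcal C_j/B_j)\cap c^{-1}(Y_{j-1}),$$
so $Y_j$ is closed by induction.

At a point $b$, call the index $j$ **old** if $q_j\in Z_{j-1}$, and **new** otherwise. Call it **singular** if $q_j\in Y_{j-1}$. Singular indices are new. We will use three facts.

**(a)** Being old and being singular are closed $G$-invariant conditions on $b$.

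**(b)** If $j$ is not singular, then $C_j\setminus Z_j\to C_{j-1}\setminus Z_{j-1}$ is an open immersion.

**(c)** Suppose $C_0$ is singular over $x=0$. After translating $y$, we have $h=x\tilde h$ and $f=x^2\tilde f$. The first index $i$ over $0$ is singular, and in §4 we may take $z=y/x$. Over a neighbourhood of $x=0$, the curve $C_i\setminus Z_i$ is then the plane curve
$$x\,(z^2+\tilde hz-\tilde f)=0.\tag{5.1}$$

### 5.3. Line bundles

Put $L_j=\omega_{\mathcal C_j/B_j}(D_j)$. There is an equivariant isomorphism
$$L_j\cong c^*L_{j-1}\otimes\mathcal O(p_j).\tag{5.2}$$
Away from the lines inserted at singular points of fibres, this is either evident or read off from (4.1). Those lines lie over $\operatorname{Sing}(\mathcal C_{j-1}/B_{j-1})\subset B_j$. This set has codimension $\ge2$, because the general fibre is smooth and non-reduced fibres occur in codimension $7$. Since $\mathcal C_j$ is Cohen–Macaulay and flat over $B_j$, the isomorphism extends across them.

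On $B_n$ put $\Lambda_j=q_j^*L_{j-1}$. Let $\psi_j$ be the pullback of $L_0$ by the image of $q_j$ in $\mathcal C_0$. We write line bundles additively. By (5.2), the bundle $\Lambda_j-\psi_j$ has an invariant section that vanishes exactly where $j$ is old.

**Lemma 5.2.** *For positive rational numbers $w_j$, the class $\sum w_j\Lambda_j$ is ample on $B_n$.*

*Proof.* The bundle $L_0$ is ample over $B_0$. By (5.2) and induction, $L_j$ has positive degree on every component of every fibre, so it is ample over $B_j$.

It is also nef over $B_0$. Indeed, it is trivial on $p_j$ by the residue map. On any complete curve in a fibre over $B_0$ that is not contained in $p_j$, it has non-negative degree by (5.2) and induction.

Suppose $\sum_{i\le j}w_i\Lambda_i$ is ample on $B_j$. Adding a small positive multiple of $\Lambda_{j+1}=L_j$ gives an ample class on $B_{j+1}=\mathcal C_j$. Adding more of this nef class preserves ampleness. ∎

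## 6. The semistable locus

Fix $n\ge7$. Choose rational numbers $w_1,\dots,w_n,\gamma$ with $|w_j-1|<1/100$ and $|\gamma-7/4|<1/100$. Write $w_I=\sum_{j\in I}w_j$. We also require
$$(w_I-\gamma)(i-2)+(w_J-\gamma)(i-4)\ne0\tag{6.1}$$
for $0\le i\le6$ and all disjoint sets $I,J$ that are not both empty. Each condition excludes a hyperplane: the coefficient of $\gamma$ is nonzero unless $i=3$, and for $i=3$ the expression is $w_I-w_J$.

Put
$$\mathcal A=\sum_jw_j\Lambda_j-\gamma\lambda.$$
This class is ample. Let $B^{ss}\subset B_n$ be the open set where some $G$-invariant section of a positive multiple of $\mathcal A$ is nonzero.

**Lemma 6.1.** $B_n^\circ\subset B^{ss}$.

*Proof.* At $b\in B_n^\circ$ no index is old, and at most two indices lie over each point of $\mathbb P^1$.

Divide a circle into arcs of lengths $w_j$, keeping indices with equal $x_j$ adjacent. Let $m_{ij}$ be the length of the overlap of arc $i$ with the antipode of arc $j$. Then $m_{ij}=m_{ji}$ and $\sum_im_{ij}=w_j$. Also $m_{ij}=0$ whenever $x_i=x_j$. Hence
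$$\mathcal A=\sum_jw_j(\Lambda_j-\psi_j)+\sum_{i<j}m_{ij}(\psi_i+\psi_j-\lambda)+\Big(\tfrac12\sum_jw_j-\gamma\Big)\lambda.$$
All coefficients are non-negative. The determinant of the values of $\eta,x\eta$ at the $i$th and $j$th points is an invariant section of $\psi_i+\psi_j-\lambda$. It is nonzero when $x_i\ne x_j$. Multiplying suitable powers of these determinants, of the sections of $\Lambda_j-\psi_j$, and of the discriminant gives an invariant section that is nonzero at $b$. ∎

### 6.1. Consequences of semistability

For $(u,v)\in\mathbb Z^2$, let $\tau_{u,v}$ be the cocharacter
$$(x,y)\mapsto(t^{u-v}x,\ t^{2u-v}y).$$
These are all the cocharacters of the diagonal torus. The coefficient $f_i$ has weight $(4-i)u+(i-2)v$, and $h_i$ has half the weight of $f_{2i}$. The action carries $\eta$ to $t^u\eta$ and $x\eta$ to $t^vx\eta$.

Let $b'\in B_n(k)$ be fixed by $\tau_{u,v}$. If $j$ is old at $b'$, then $\Lambda_j$ has weight zero there. Indeed, $\mathbb G_m$ fixes the relevant connected component of $Z_{j-1}$ pointwise, and it acts trivially on $L_{j-1}$ at a marked point of that component. If $j$ is new, then $\Lambda_j=\psi_j$ near $b'$. So the weight on the fibre of $\mathcal A$ at $b'$ is
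$$\mu=(w_I-\gamma)u+(w_J-\gamma)v,\tag{6.2}$$
where $I$ and $J$ are the sets of new indices at $b'$ with $x_j\ne\infty$ and $x_j=\infty$ respectively.

Now let $b\in B^{ss}(k)$, and suppose $\tau_{u,v}(t)(h,f)$ has a limit as $t\to0$. By properness, $\tau_{u,v}(t)b$ has a limit $b'$. An invariant section of $m\mathcal A$ that is nonzero at $b$ has order $m\mu$ at $t=0$ along this orbit. Hence $\mu\ge0$. By fact (a), indices that are old at $b$ are old at $b'$, and indices that are singular at $b$ are singular at $b'$.

Call $s\in\mathbb P^1$ **deep** if, after acting by $G(k)$, we can arrange $s=0$, $x^2\mid h$ and $x^4\mid f$. For a ribbon every point is deep.

**Lemma 6.2.** *At any $b\in B^{ss}(k)$ the following hold.*

- **(S1)** *There are at least four new indices.*
- **(S2)** *If $C_0$ is a ribbon, there are at most three singular indices.*
- **(S3)** *At most one singular index lies over each deep point.*
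- **(S4)** *If $C_0$ is singular over $s$, at least two new indices lie over $\mathbb P^1\setminus\{s\}$.*

*Proof.* All index sets below refer to $b$.

For (S1), take $(u,v)=(1,1)$. The limit exists, and $0\le\mu\le\sum_{j\text{ new}}w_j-2\gamma$.

For (S2), arrange $h=f=0$ and take $(-1,-1)$. Then $0\le\mu\le2\gamma-\sum_{j\text{ singular}}w_j$.

For (S3), arrange $x^2\mid h$ and $x^4\mid f$, and take $(-1,0)$. The limit exists, and every $x_j\ne0$ flows to $\infty$. Then
$$0\le\mu\le\gamma-\sum_{j\text{ singular},\ x_j=0}w_j.$$

For (S4), arrange $s=0$, $x\mid h$ and $x^2\mid f$, and take $(0,1)$. The limit exists, and
$$0\le\mu\le\sum_{j\text{ new},\ x_j\ne0}w_j-\gamma.$$

The four claims follow from the bounds on $w_j$ and $\gamma$. ∎

Conditions (S1) and (S4) will exclude wild automorphisms. Conditions (S2) and (S3) will control the singularities.

### 6.2. Stabilizers

**Proposition 6.3.** *The scheme-theoretic stabilizer $\Gamma\subset G_k$ of a point $b\in B^{ss}(k)$ is finite and diagonalizable, and $\Gamma\cap N$ is trivial.*

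*Proof.* Let $n_s$ be the number of new indices over $s$. We first show
$$\sum_s\min(n_s,2)\ge4.\tag{6.3}$$
If all $n_s\le2$, this is (S1). If $C_0$ is smooth over $s$, then $n_s$ is at most the number of points of $C_0$ over $s$, so $n_s\le2$. Thus if some $n_s\ge3$, the curve $C_0$ is singular over $s$, and (6.3) follows from (S4).

*The intersection with $N$.* Let $R$ be a $k$-algebra and $g\in(\Gamma\cap N)(R)$. Since $g$ fixes $(h,f)$, we have $2g=0$ and $g(h-g)=0$. So we may assume $\operatorname{char}k=2$. Since $g$ fixes the images of the $q_j$ in $\Sigma$, it vanishes at every $s$ with $n_s\ge1$.

Suppose $n_s\ge2$, and move $s$ to $0$. There are two cases.

- If $C_0$ is smooth over $0$, it has two points there, so $h(0)\neq0$. Then $h-g$ has unit constant term, and $g(h-g)=0$ gives $g=0$.
- If $C_0$ is singular over $0$, the second new index over $0$ gives a point $(0,z_0)$ of the curve (5.1). The action of $g$ on $I^\vee$, and hence on this chart, is $z\mapsto z+g/x$. It fixes the point, so $x^2\mid g$.

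By (6.3), the cubic form $g$ vanishes on a divisor of degree four. So $g=0$.

*Diagonalizability.* We have shown that $\Gamma$ embeds in $\mathrm{GL}_2$. By (6.3) the $x_j$ take at least two values, and $\Gamma$ fixes them. So $\Gamma$ embeds in a torus.

*Finiteness.* Suppose $\Gamma$ is infinite. After conjugating, $b$ is fixed by some $\tau_{u,v}$ with $(u,v)\ne(0,0)$. Applying $\mu\ge0$ to this cocharacter and its inverse gives $\mu=0$.

By (6.1) and (6.2), the vector $(u,v)$ is not proportional to $(i-2,i-4)$ for any $0\le i\le6$. So no $f_i$ or $h_i$ has weight zero, which forces $h=f=0$. The cases $i=2$ and $i=4$ also give $u\ne0$ and $v\ne0$.

By (S1) and (S2), some index $j$ is new and not singular. We may assume $x_j=0$. Indeed, if $u=v$ the cocharacter is central in $\mathrm{GL}_2$. Otherwise $x_j\in\{0,\infty\}$, and we may interchange these two points.

By (S3) and facts (b) and (c), $q_j$ is a smooth point of the curve $xz^2=0$. So $q_j=(0,z_0)$ with $z_0\ne0$. But $\tau_{u,v}(t)$ multiplies $z=y/x$ by $t^u$, so it moves $q_j$. This is a contradiction. ∎

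### 6.3. Singularities

**Proposition 6.4.** *The scheme $B^{ss}$ has elliptic cone singularities.*

*Proof.* Let $b\in B^{ss}(\overline{\mathbb F}_p)$. The singularities of $C_n$ that lie in $Z_n$ are nodes.

*Case 1: $C_0$ is reduced.* Over a deep point, the singularities of $C_n\setminus Z_n$ are planar, by (S3) and facts (b) and (c).

Consider a singularity of $C_0$ over a point that is not deep, and move it to the origin. If $y^2+h_1xy-f_2x^2$ has distinct factors, the singularity is a node. Otherwise a translation gives $h_1=f_2=0$. Then $f_3\ne0$, and the singularity is an ordinary cusp. In both cases it has genus $\le1$.

Stabilization $c:C'\to C$ does not increase the total genus of the singularities over a point. Indeed, functions are constant on the contracted line, so $c_*\mathcal O_{C'}^{sn}\subset\mathcal O_C^{sn}$. Since $Rc_*\mathcal O_{C'}=\mathcal O_C$, this gives
$$c_*(\mathcal O_{C'}^{sn}/\mathcal O_{C'})\subset\mathcal O_C^{sn}/\mathcal O_C.$$
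So the remaining singularities of $C_n$ are Gorenstein of genus $\le1$. By Lemma 3.1 they are nodes or elliptic points. Lemmas 5.1 and 3.2(1) now apply.

*Case 2: $C_0$ is the ribbon $y^2=0$.* By (S2) and (S3), there are $r\le3$ singular indices, and they lie over distinct points.

Blow up the corresponding $r$ points of the zero section of $\Sigma_k$. Let $P$ be the strict transform of the zero section and $E_1,\dots,E_r$ the exceptional curves. Then $P^2=3-r$. By facts (b) and (c), $C_n\setminus Z_n$ is an open neighbourhood of $P$ in the divisor
$$F=2P+E_1+\dots+E_r.$$
So $C_n$ is a local complete intersection curve. The obstructions to deforming it therefore lie in $H^1(\mathcal T^1)$, where $\mathcal T^1=\mathcal Ext^1(\mathbb L_{C_n},\mathcal O)$.

The sheaf $\mathcal T^1$ is supported on $P$ and finitely many nodes. Modulo a subsheaf of finite length, it is a quotient of $\mathcal O(F)|_{2P}$. This last sheaf is an extension of line bundles on $P\cong\mathbb P^1$ of degrees
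$$F\cdot P=6-r\qquad\text{and}\qquad(F-P)\cdot P=3.$$
Thus $H^1(\mathcal T^1)=0$. By Lemma 5.1, $B_n$ is smooth over $\mathbb Z$ at $b$. ∎

## 7. The quotient

The group $G$ is not reductive, so we first divide by $N$.

**Proposition 7.1.** *The stack $\mathcal X=[B^{ss}/G]$ has finite inertia, and its coarse space is projective over $\mathbb Z$.*

*Proof.* Let $S=\{f_0=f_2=f_4=f_6=0\}\subset B_0$. The action map $N\times S\to B_0$ is a map $\mathbb A^{11}\to\mathbb A^{11}$. It is homogeneous when $g$ and $h$ have degree $1$ and $f$ has degree $2$.

Over a field, a point mapping to $0$ has $h=2g$ and $f=-g^2$. The equations of $S$ then read
$$g_0^2=g_1^2+2g_0g_2=g_2^2+2g_1g_3=g_3^2=0,$$
which force $g=0$. So the action map is finite. Being a finite map between affine spaces of the same dimension, it is flat and surjective.

Put $S_n=S\times_{B_0}B_n$. Then $S_n\to[B_n/N]$ is finite, flat and surjective, say of degree $\delta$. So $[B_n/N]$ is the quotient of the quasi-projective scheme $S_n$ by a finite flat groupoid.

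By the standard theory of such quotients, it has a coarse space $W$ that is a separated scheme of finite type. The map $S_n\to W$ is finite and surjective, and the formation of $W$ commutes with flat base change. Likewise $[B_0/N]$ has an affine coarse space $Q$. Since $S_n\to S\to Q$ is proper, so is $W\to Q$.

Let $\mathcal L$ be a line bundle on $[B_n/N]$. Zariski locally on $W$, its pullback to $S_n$ is trivial, and the norm of a trivialization trivializes $\mathcal L^\delta$. So $\mathcal L^\delta$ descends to $W$. In particular, a positive multiple of $\mathcal A$ descends. The descended bundle is ample, because $W$ is proper over $Q$ and the pullback to the finite cover $S_n$ is ample.

By flat base change, the action of $\mathrm{GL}_2=G/N$ and the linearization descend to $W$. Invariant sections on $W$ are the same as $G$-invariant sections on $B_n$. Thus $B^{ss}$ is the preimage of $W^{ss}$. Also $H^0(B_n,\mathcal O)=\mathcal O(B_0)$, whose $\tau_{1,1}$-invariants are $\mathbb Z$.

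By Proposition 6.3, $[B^{ss}/N]$ has trivial stabilizers, so it equals its coarse space $W^{ss}$. Hence $\mathcal X=[W^{ss}/\mathrm{GL}_2]$. Its stabilizers are finite, and (R3) applies. ∎

**Proof of Theorem A for $g=2$.** By Lemma 6.1, $\mathcal X$ contains $\mathcal M_{2,n}$ as an open substack. A nontrivial automorphism of a smooth curve of genus two has at most six fixed points. Since $n\geq7$, this substack is a scheme $M_{2,n}$.

By Propositions 6.4 and 3.3, a sequence of blow-ups away from $M_{2,n}$ gives a stack $\mathcal X'$ smooth over $\mathbb Z$. Blow-ups are representable and separated. So by Propositions 6.3 and 7.1, $\mathcal X'$ has finite inertia and diagonalizable stabilizers.

Apply (R4) to $\mathcal X'$, and let $X_{2,n}$ be the resulting coarse space. It is smooth over $\mathbb Z$. Functoriality for the maps $\mathcal X'\leftarrow M_{2,n}\to\operatorname{Spec}\mathbb Z$ shows that all centres avoid $M_{2,n}$.

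We check that each step preserves projectivity of the coarse space. A root construction does not change the coarse space. Let $\mathcal Y'\to\mathcal Y$ be one of the blow-ups, and let $Y'\to Y$ be the induced proper map of coarse spaces. The stabilizers act trivially on some positive power of $\mathcal O(1)$. Since $\mathcal Y'$ is tame, this power descends to $Y'$.

Étale locally on $Y$, there is a finite flat cover $V\to\mathcal Y$ with $V$ affine. Then $V\times_{\mathcal Y}\mathcal Y'\to Y'$ is finite and surjective, and $\mathcal O(1)$ is ample on its source. So the descended bundle is ample over $Y$. It follows that $X_{2,n}$ is a projective scheme over $\mathbb Z$.

Its generic fibre is geometrically irreducible, because that of $B_n$ is. By smoothness and properness all its fibres are geometrically irreducible, and $M_{2,n}$ is dense in each. ∎

## 8. Proofs of the corollaries

**Proof of Corollary B.** The complex fibre of $X_{g,n}$ is birational to $\overline M_{g,n}$. Schwarz [Sw] and Barros–Mullane [BM] proved that the moduli space of $n$-pointed hyperelliptic curves of genus $g\ge2$ is of general type for $n\ge4g+7$. For $g=2$ this says that $\overline M_{2,n}$ is of general type for $n\ge15$.

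So for $d\ge18$, the scheme $X_{2,d-3}$ has relative dimension $d$ and generic fibre of general type. Plurigenera are upper semicontinuous, so the canonical bundle is big on every fibre.

Bini and Fontanari [BF] proved that $\overline M_{1,11}$ has Kodaira dimension $0$, and that $\overline M_{1,n}$ has Kodaira dimension $1$ for $n\ge12$. This gives the claim about $X_{1,11}$. The product of $\kappa$ copies of $X_{1,12}$ has generic fibre of Kodaira dimension $\kappa$. ∎

**Proof of Corollary C.** Put $n=k-1$. By Consani–Faber [CF], the part $H$ of $H^n(\overline{\mathcal M}_{1,n})$ that is alternating under the symmetric group realizes the motive of cusp forms of weight $k$. Its Hodge types are $(n,0)$ and $(0,n)$.

Classes supported on the boundary have no components of these types. So $H$ injects into the lowest weight part of $H^n(M_{1,n})$. By Deligne's mixed Hodge theory, that part is the image of $H^n$ of any smooth compactification, in particular of $X_{1,n}$. The restriction maps in $\ell$-adic cohomology are Galois equivariant. This proves the first claim.

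For $k=12$, Ramanujan's form $\Delta$ gives $h^{11,0}(X_{1,11,\mathbb C})\ne0$. By smooth proper base change and the Weil conjectures, Frobenius at any prime $p$ has eigenvalues of absolute value $p^{11/2}$ on $H^{11}$. They cannot cancel against other degrees in the trace formula. So $\#X_{1,11}(\mathbb F_{p^r})$ is not a polynomial in $p^r$. ∎
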